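\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Bunching is necessary for $C^1$ horospherical foliations in odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if a closed negatively curved manifold of odd dimension has a $C^\alpha$ horospherical foliation, with $1\leq\alpha\leq 2$, then its geodesic flow satisfies the corresponding bunching inequality. The same holds for non-orientable $4$-manifolds. We then construct, in dimension $4$ and in every odd dimension $n\geq 5$, closed negatively curved manifolds on which no negatively curved metric has a $C^1$ horospherical foliation.
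\end{abstract}

\maketitle

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\geq 3$ and negative sectional curvature. By the regularity of its horospherical foliation we mean that of the stable bundle $E^s$ of the geodesic flow, or equivalently of the unstable bundle $E^u$. For $1<\alpha\leq 2$, $C^\alpha$ means $C^1$ with an $(\alpha-1)$-H\"older derivative.

Hirsch and Pugh \cite{HP75} proved that the foliation is $C^1$ under strict $1/4$ pinching. Hasselblatt \cite{Has94a} obtained $C^{2a-}$ under $a^2$ pinching, and Guedes Bonthonneau \cite{GB24}, improving on \cite{Has94b}, showed that pointwise pinching is enough for this. In these results the curvature serves to control Lyapunov exponents. If $\lambda_-(c)$ and $\lambda_+(c)$ are the smallest and largest unstable exponents of a closed geodesic $c$, define the \emph{bunching constant}
\[
\beta(g)=\inf_c \frac{2\lambda_-(c)}{\lambda_+(c)}\in(0,2].
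\]
The foliation is $C^\alpha$ for every $\alpha<\beta(g)$; see \cite{Has94b,Has94c} and Lemma \ref{lem:uniform} below.

One would like to know whether anything other than bunching can produce regularity. Perturbation arguments show that bunching is \emph{generically} necessary \cite{Has94a,HW99}, but they say nothing about a given metric. At the top of the scale there are statements valid for every metric. A $C^\infty$ foliation forces $g$ to be locally symmetric \cite{BFL92,BCG95}, and so does a $C^2$ foliation, if one combines \cite{Ham95} with the recent preprint \cite{Ope26} on Katok's entropy conjecture. Our first result goes down to the Hirsch--Pugh threshold, with no pinching or genericity assumption.

\begin{theorem}\label{thm:main}
Assume that $n$ is odd, or that $n=4$ and $M$ is not orientable. If the horospherical foliation is $C^\alpha$ for some $\alpha\in[1,2]$, then $\beta(g)\geq\alpha$. In particular, if it is $C^1$, every closed geodesic satisfies $\lambda_+\leq 2\lambda_-$.
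\end{theorem}

On these manifolds, the foliation is therefore $C^{1+\epsilon}$ for some $\epsilon>0$ if and only if $\beta(g)>1$. Butler \cite{But18} proved that $\beta(g)=2$ only in constant curvature. So in variable curvature, as soon as the foliation is $C^1$, the supremum of the $\alpha$ for which it is $C^\alpha$ is exactly $\beta(g)$.

Gromov and Thurston \cite{GT87} discovered that the topology of $M$ can obstruct pinching. Since Theorem \ref{thm:main} applies to every metric, we can use it to show that topology can obstruct regularity itself.

\begin{theorem}\label{thm:examples}
Let $n=4$, or let $n\geq 5$ be odd. There is a closed $n$-manifold which carries negatively curved metrics, none of which has a $C^1$ horospherical foliation. For odd $n$, the conclusion extends to all closed negatively curved $n$-manifolds whose fundamental group is quasi-isometric to that of the example.
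\end{theorem}

We know of no earlier examples of this kind. There are none in dimensions $2$ and $3$, where a hyperbolic metric is always available.

Let us describe the argument. When the foliation is $C^1$, each horosphere carries an affine structure, that of Kanai's connection \cite{Kan88}. In affine coordinates the Riccati equation is solved by a quadrature, and its singularities are recorded by a distribution $\mathcal{R}_\xi$ attached to each point $\xi$ at infinity. This object is similar in spirit to the templates of \cite{TZ23}. A single closed geodesic with $2\lambda_-<\alpha\lambda_+$ forces one component of $\mathcal{R}_\xi$ to vanish at one point $\xi$. The linear relations satisfied by $\mathcal{R}_\xi$ turn out to define a reduction of the structure group of the sphere at infinity. The topology of the sphere then turns this single relation into an elliptic system, and the foliation must be $C^\infty$. The use of structure groups of spheres goes back to Brin and Gromov \cite{BG80}; see also \cite{Fer91} for smooth foliations in odd dimension. For partially hyperbolic Anosov maps of $\mathbb{T}^3$, rigidity was deduced from excess regularity in \cite{XZ24}.

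For Theorem \ref{thm:examples}, we combine Pansu's relation between expansion rates and $L^p$ cohomology \cite{Pan89} with the groups of Bourdon's buildings \cite{Bou97}. We place these groups in closed manifolds by a variant of the Gromov--Thurston construction in which the branch loci cross.

We do not settle the remaining even-dimensional cases of Theorem \ref{thm:main}, where reductions of the structure group do exist, as in complex hyperbolic geometry. Nor do we treat $\alpha<1$, where the affine structures are missing.

\section{An estimate on Busemann functions}\label{sec:busemann}

We normalize the curvature so that $-\kappa^2\leq K\leq -1$, and set $m=n-1$. Let $X$ be the universal cover, $\Gamma=\pi_1(M)$, and $o\in X$. The action of $\Gamma$ on the sphere $\partial X$ is minimal. For $\xi\in\partial X$, let $b_\xi$ be the Busemann function with $b_\xi(o)=0$. By the stable manifold theorem, $b_\xi$ is smooth and depends continuously on $\xi$ in $C^\infty(X)$. By cocompactness, each $\nabla^j b_\xi$ with $j\geq 1$ is bounded, uniformly in $\xi$.

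For $v=-\nabla b_\xi(x)$, put $U(v)=\nabla^2b_\xi(x)$. This symmetric operator kills $v$ and satisfies $1\leq U(v)\leq\kappa$ on $v^\perp$. The spaces $E^s(v)$ and $E^u(v)$ are the graphs over $v^\perp$ of $-U(v)$ and $U(-v)$, so the foliation has the regularity of $U$. Until the end of \S\ref{sec:proof}, we assume that $U$ is $C^1$.

\begin{proposition}\label{prop:busemann}
For every $k\geq 1$ there is $C_k$ such that, for all $\xi,\eta\in\partial X$, we have at every point of $X$
\[
|\nabla^k(b_\eta-b_\xi)|\leq C_k\,|\nabla(b_\eta-b_\xi)|.
\]
\end{proposition}

\begin{proof}
Let $h=b_\eta-b_\xi$ and $\theta=|\nabla h|$. All constants below are independent of $\xi$ and $\eta$. Since $U$ is Lipschitz, $|\nabla^2h|\leq L\theta$ for some $L$, and so
\begin{equation}\label{eq:harnack}
\theta(x')\leq e^{L\,d(x,x')}\theta(x).
\end{equation}
All derivatives of $\nabla h$ are bounded. Interpolation on unit balls and \eqref{eq:harnack} thus give $|\nabla^jh|=O(\theta^{1/2})$ for each $j\geq1$. Let $Z=-\nabla b_\xi$. The gradients of both Busemann functions have length one, so $Zh=|\nabla h|^2/2$. By the Leibniz rule,
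\begin{equation}\label{eq:source}
|\nabla^j(Zh)|=O(\theta)\qquad\text{for each }j\geq 0.
\end{equation}

Fix an integer $k\geq L+2$, and set $T=\nabla^kh$ and $R=\sum_{1\leq j<k}|\nabla^jh|$. Expand \eqref{eq:source} for $j=k-1$ and $j=k$, using $\nabla Z=-U(Z)$. Commuting covariant derivatives only costs $O(R)$. We find that the contraction of $T$ with $Z$ in any slot is $O(R)$, and that
\[
\nabla_ZT=\sum_{i=1}^k T(\,\cdot\,,\dots,U(Z)\,\cdot\,,\dots,\cdot\,)+O(R),
\]
with $U(Z)$ in the $i$-th slot. By the first fact we may replace $U(Z)$ with $U(Z)+Z\otimes Z\geq 1$. Then $\nabla_ZT=\mathcal{U}T+O(R)$, where $\mathcal{U}$ is symmetric and $\mathcal{U}\geq k$. As $T$ is bounded, integration along the ray $(x_t)$ from $x$ to $\xi$ gives
\begin{equation}\label{eq:integrated}
|T(x)|\leq C\int_0^\infty e^{-kt}R(x_t)\,dt.
\end{equation}

For $\epsilon>0$, the number $N_\epsilon=\sup_X|T|/(\theta+\epsilon)$ is finite. Interpolating again on unit balls and using \eqref{eq:harnack}, we get for every $\delta>0$
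\[
R\leq(\delta N_\epsilon+C_\delta)(\theta+\epsilon).
\]
Insert this in \eqref{eq:integrated} and use \eqref{eq:harnack} once more, to obtain $N_\epsilon\leq C(\delta N_\epsilon+C_\delta)$. With $\delta=1/(2C)$, this bounds $N_\epsilon$ independently of $\epsilon$. Hence $|T|$ and $R$ are both $O(\theta)$.
\end{proof}

The weak stable distribution is $C^1$, so the weak stable foliation has $C^1$ holonomies. Each of its leaves meets each sphere $S_xX$ once, and transversally. Give $\partial X$ the differentiable structure of $S_oX$. Then $(x,\xi)\mapsto-\nabla b_\xi(x)$ is a $C^1$ diffeomorphism from $X\times\partial X$ to $SX$, and $\Gamma$ acts on $\partial X$ by $C^1$ diffeomorphisms. Integrating from $o$ shows that $b_\xi(x)$ is $C^1$ in $\xi$. We can thus define
\[
V_\xi=T_\xi^*\partial X,\qquad y_\xi:X\to V_\xi,\qquad y_\xi(x)=d_\xi\big(b_\xi(x)\big).
\]

\begin{lemma}\label{lem:charts}
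The map $y_\xi$ is smooth, and depends continuously on $\xi$ in the $C^\infty$ topology. It is constant along geodesics ending at $\xi$, and maps each horosphere centered at $\xi$ diffeomorphically onto $V_\xi$. For $\gamma\in\Gamma$,
\begin{equation}\label{eq:equivariance}
y_{\gamma\xi}(\gamma x)=\gamma_*\big(y_\xi(x)-y_\xi(\gamma^{-1}o)\big),
\end{equation}
where $\gamma_*$ denotes the action on $T^*\partial X$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:busemann}, the difference quotients of $\xi\mapsto b_\xi$ are bounded in $C^\infty(X)$. So the $y_\xi$ are smooth, with uniform bounds on compact sets. Since they vary continuously in $C^0$, they do so in $C^\infty$. Differentiating $b_{\gamma\xi}(\gamma x)=b_\xi(x)-b_\xi(\gamma^{-1}o)$ gives \eqref{eq:equivariance}. The map $\xi\mapsto\nabla b_\xi(x)$ is a diffeomorphism onto $S_xX$. Hence $d_xy_\xi$ kills $\nabla b_\xi$, and identifies the tangent space to the horosphere $\mathcal{H}$ through $x$ with $V_\xi$. Let $|\cdot|_x$ be the resulting norm on $V_\xi$.

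By the inverse function theorem, \eqref{eq:equivariance} and cocompactness, there is $\delta>0$, independent of $(x,\xi)$, with two properties. First, $y_\xi$ is injective on the $\delta$-ball of $\mathcal{H}$ around $x$. Second, $y_\xi(\mathcal{H})$ contains $y_\xi(x)+u$ whenever $|u|_x<\delta$. Flowing towards $\xi$ for time $t$ preserves $y_\xi$, and multiplies horospherical distances and the norms $|u|_x$ by at most $e^{-t}$. Taking $t$ large proves injectivity and surjectivity.
\end{proof}

\section{The Riccati equation in affine coordinates}

Fix $\xi$, and identify each horosphere $\mathcal{H}_t=\{b_\xi=-t\}$ with $V_\xi$ by $y_\xi$. A point $y\in V_\xi$ corresponds to a geodesic ending at $\xi$. Let $v_t$ be its velocity on $\mathcal{H}_t$, and $J_t:V_\xi\to v_t^\perp$ the inverse of $dy_\xi$. Define two functions of $y$, with values in the space $\Sym^2V_\xi$ of quadratic forms on $V_\xi^*$:
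\[
G_t=J_t^{-1}(J_t^{-1})^*,\qquad P_t=J_t^{-1}\big(U(v_t)+U(-v_t)\big)^{-1}(J_t^{-1})^*.
\]
The first is the dual metric of $\mathcal{H}_t$, and is smooth. In the second, the only term which may fail to be smooth in $(t,y)$ is $U(-v_t)$. We write $D$ for the ordinary derivative on $V_\xi$.

\begin{lemma}\label{lem:quadrature}
We have $\partial_tP_t=G_t$. Moreover, for each $j$ and for $t\geq0$, $D^jG_t=O(e^{(2\kappa-j)t})$, locally uniformly in $(\xi,y)$.
\end{lemma}

\begin{proof}
In a parallel frame, write $U=U(v_t)$ and $S=U(v_t)+U(-v_t)$. Both $-U$ and $S-U$ solve the Riccati equation of the geodesic. Subtracting the two equations gives
\[
S'=U^2-(S-U)^2=SU+US-S^2,
\]
that is, $(S^{-1})'=1-US^{-1}-S^{-1}U$. Since $J_t$ is a stable Jacobi tensor, $(J_t^{-1})'=J_t^{-1}U$. The first claim follows.

The norm of the tensor $D^jG_t(y)$, measured with the metric of $\mathcal{H}_t$, defines a continuous function on $X\times\partial X$. It is $\Gamma$-invariant because \eqref{eq:equivariance} is affine, so it is bounded. Between times $0$ and $t$, the norm of a vector of $V_\xi$ is multiplied by at most $e^{-t}$, and that of a covector by at most $e^{\kappa t}$. The tensor $D^jG_t$ is evaluated on $j$ vectors and two covectors, whence the estimate.
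\end{proof}

From now on we fix an integer $k>2\kappa$; note that $k\geq3$. In the sense of distributions on $V_\xi$, we may define
\begin{equation}\label{eq:R}
\mathcal{R}_\xi=\lim_{t\to+\infty}D^kP_t=D^kP_0+\int_0^\infty D^kG_t\,dt.
\end{equation}
The integral is a smooth function of $y$, and depends continuously on $\xi$ in the $C^\infty$ topology. So $\mathcal{R}_\xi$ is weakly continuous in $\xi$. An element of $\Gamma$ only shifts the parameter $t$, so $\mathcal{R}$ is equivariant under the affine maps \eqref{eq:equivariance}. We consider the linear relations with constant coefficients between its components:
\[
\mathcal{K}_\xi=\{\tau\in\Sym^kV_\xi\otimes\Sym^2V_\xi^*\ :\ \langle\tau,\mathcal{R}_\xi\rangle=0\text{ on }V_\xi\}.
\]
By what precedes, this family of vector spaces is $\Gamma$-invariant and has a closed graph.

\begin{proposition}\label{prop:periodic}
Assume that $U$ is $C^\alpha$ with $1\leq\alpha\leq 2$, and that a closed geodesic satisfies $2\lambda_-<\alpha\lambda_+$. Let $\xi$ be the forward endpoint of a lift. Then $u^k\otimes w^2\in\mathcal{K}_\xi$ for some nonzero $u\in V_\xi$ and $w\in V_\xi^*$.
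\end{proposition}

\begin{proof}
Let $\gamma\in\Gamma$ translate the lift towards $\xi$ by the period $\ell$. Then $\gamma^{-1}$ sends $\mathcal{H}_{t+\ell}$ to $\mathcal{H}_t$, and induces an affine map $A$ of $V_\xi$. The lift is a fixed point of $A$, which we take as origin. Then $A$ is conjugate to the linearized Poincar\'e map on $E^s$. The stable exponents are the opposites of the unstable ones. Choosing $u$ and $w$ in the appropriate generalized eigenspaces, and setting $w_j=w\circ A^{-j}$, we have
\[
|A^ju|=e^{-j\ell\lambda_++o(j)},\qquad |w_j|=e^{j\ell\lambda_-+o(j)}.
\]
By equivariance,
\[
p_j(y):=P_{j\ell}(y)(w,w)=P_0(A^jy)(w_j,w_j).
\]
Now $A$ is a contraction and $P_0$ is locally $C^\alpha$. So, for $(y,s)$ in a compact set,
\[
|\partial_up_j(y+su)-\partial_up_j(y)|\leq C|A^ju|^\alpha|w_j|^2\longrightarrow0.
\]
Taking $y$ in a hyperplane transverse to $u$, we see that $\partial_up_j$ is the sum of a function constant in the direction $u$ and a function tending to $0$ locally uniformly. Thus $\partial_u^2p_j\to0$ as distributions, and
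\[
\langle u^k\otimes w^2,\mathcal{R}_\xi\rangle=\lim_j\partial_u^kp_j=0.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $H_\xi\subset GL(V_\xi)$ be the stabilizer of $\mathcal{K}_\xi$, and $H_\xi^0$ its identity component. The next statement will produce many relations from the one we have.

\begin{proposition}\label{prop:transitive}
If $n$ is odd, or if $n=4$ and $M$ is not orientable, then $H_\xi^0$ acts transitively on the rays of $V_\xi$, and also on the rays of $V_\xi^*$.
\end{proposition}

\begin{proof}
The set where $\dim\mathcal{K}_\xi$ is maximal is closed and $\Gamma$-invariant. By minimality the dimension is constant, and so $\mathcal{K}$ is a continuous subbundle.

Reading $\mathcal{K}_\xi$ in all frames of $V_\xi$, we get an orbit $O_\xi$ of $GL_m(\R)$ in a fixed Grassmannian. For each $\xi$, the set $\{\eta:O_\eta\subset\overline{O_\xi}\}$ is nonempty, closed and invariant, so it is all of $\partial X$. Thus the orbits $O_\xi$ all have the same closure. An orbit of a real algebraic action is open in its closure, so they are all equal to a single orbit $O$. Pick $\mathcal{K}_0\in O$, with stabilizer $H$. Being locally closed, $O$ is homeomorphic to $GL_m(\R)/H$. It follows that the frames in which $\mathcal{K}_\xi$ reads as $\mathcal{K}_0$ form a continuous principal $H$-bundle over $\partial X=\mathbb{S}^m$. This is a $\Gamma$-invariant reduction of $T^*\mathbb{S}^m$, and its frames identify $H_\xi$ with $H$.

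Suppose that $m$ is even. The reduction is given by a clutching map $c:\mathbb{S}^{m-1}\to H^0$. For $u\neq0$, the degree of $s\mapsto c(s)u/|c(s)u|$ is, up to sign, the Euler number $2$ of the sphere. This map is therefore onto, and $H^0$ is transitive on the rays of $\R^m$. The same argument for $T\mathbb{S}^m$ deals with the dual.

Suppose now that $m=3$ and that $M$ is not orientable. If the maximal compact subgroup of $H^0$ is conjugate to $SO(3)$, we are done. Otherwise it is trivial or a circle, so $\pi_2(H^0)=\pi_3(H^0)=0$. The $H$-bundle then has a section, and two sections differ by a map $\mathbb{S}^3\to H$ homotopic to a constant. A section and a vector of $\R^3\setminus\{0\}$ determine a nowhere vanishing $1$-form. The homotopy class of its kernel does not depend on these choices, so it is preserved by $\Gamma$. Now a homotopy class of plane fields on the oriented $3$-sphere has an invariant in $2+4\Z$, which changes sign with the orientation \cite[\S4]{Gom98}. No such class is preserved by an orientation-reversing diffeomorphism. Since $\Gamma$ contains one, this is a contradiction.
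\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\beta(g)<\alpha$, and take $\xi,u,w$ from Proposition \ref{prop:periodic}. By \eqref{eq:R}, $P_0$ solves the system with constant coefficients
\begin{equation}\label{eq:system}
\langle\tau,D^kP_0\rangle=-\int_0^\infty\langle\tau,D^kG_t\rangle\,dt,\qquad\tau\in\mathcal{K}_\xi.
\end{equation}
We claim that its symbol is injective. Let $\zeta\in V_\xi^*$ and $Q\in\Sym^2V_\xi$ be nonzero. For $h\in H_\xi^0$, the tensor $\tau_h=(hu)^k\otimes(hw)^2$ lies in $\mathcal{K}_\xi$, and
\[
\langle\tau_h,\zeta^k\otimes Q\rangle=\zeta(hu)^k\,Q(hw,hw).
\]
Both factors are analytic functions on the connected Lie group $H_\xi^0$. By Proposition \ref{prop:transitive}, neither vanishes identically. So their product is nonzero somewhere, which proves the claim.

In the frames of the $H$-bundle, the operator on the left of \eqref{eq:system} is the same at every point of $\partial X$. Interior estimates for overdetermined elliptic systems now show that $P_0$ is smooth for every $\xi$, with derivative bounds locally uniform in $(\xi,y)$. Since $\partial_tP_t=G_t$, the same holds for $P_t(y)$ as a function of $(t,y)$. Hence $v\mapsto U(-v)$ is uniformly smooth along weak stable leaves. It is always uniformly smooth along strong unstable leaves.

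By Journ\'e's lemma \cite{Jou88}, a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. So the Anosov splitting is $C^\infty$. The geodesic flow is then smoothly conjugate to that of a locally symmetric space \cite{BFL92}, and $g$ itself is locally symmetric \cite{BCG95}. Negatively curved symmetric spaces of non-constant curvature have even dimension. In dimension $4$ there is only the complex hyperbolic plane, all of whose isometries preserve orientation. So $g$ has constant curvature, and $\beta(g)=2\geq\alpha$, a contradiction.
\end{proof}

\section{Groups that forbid bunching}

In this section, $M$ is any closed negatively curved $n$-manifold, normalized as in \S\ref{sec:busemann}. For $d\geq2$, consider the graph product of cyclic groups over a pentagon
\[
\Lambda_d=\big\langle s_1,\dots,s_5\ \big|\ s_1^d=\dots=s_4^d=s_5^2=1,\ [s_i,s_{i+1}]=1\ (i\in\Z/5)\big\rangle.
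\]

\begin{proposition}\label{prop:obstruction}
There is $d_0$, depending only on $n$, such that if $d\geq d_0$ and $\Lambda_d$ embeds quasi-isometrically in $X$, then $\beta(g)<1$.
\end{proposition}

The ideas are those of \cite{Pan89,Bou97,BP03}, and we give a direct proof. We first pass from closed geodesics to all orbits. For $v\in SM$, let $J^u(t)$ and $J^s(t)$ be the unstable and stable Jacobi tensors along its geodesic, equal to the identity at $t=0$.

\begin{lemma}\label{lem:uniform}
For every $\epsilon>0$ there is $C$ such that, for all $v$ and all $t\geq0$,
\[
\|J^u(t)\|\,\|J^u(t)^{-1}\|^{2/\beta(g)}\leq Ce^{\epsilon t}.
\]
\end{lemma}

\begin{proof}
The logarithm of the left side is a continuous subadditive cocycle. By \cite{Sch98}, its uniform growth rate is the supremum of $\lambda_+(\mu)-2\lambda_-(\mu)/\beta(g)$ over ergodic measures $\mu$. For a H\"older linear cocycle over a subshift of finite type, the exponents of an ergodic measure are limits of exponents of periodic orbits \cite[Theorem 1.4]{Kal11}. Apply this to a symbolic coding of the flow \cite{Bow73}. The inequality $\lambda_+\leq2\lambda_-/\beta(g)$ is homogeneous in the exponents, so it passes from closed geodesics to every $\mu$.
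\end{proof}

Let $\Phi:X\to T_oX$ be a smooth map equal to the radial projection $\exp_o^{-1}(x)/d(o,x)$ outside the unit ball.

\begin{lemma}\label{lem:Lp}
If $\beta(g)\geq1$, then $|d\Phi|\in L^{2n}(X)$.
\end{lemma}

\begin{proof}
For $v\in S_oX$, let $Y(t)$ be the Jacobi tensor with $Y(0)=0$ and $Y'(0)=1$. In polar coordinates, the volume density is $\det Y$, and $|d\Phi|=\|Y^{-1}\|$ for $t\geq 1$. We have
\[
Y=(J^u-J^s)\big(U(v)+U(-v)\big)^{-1},\qquad |J^s(t)z|\leq e^{-2t}|J^u(t)z|.
\]
So for $t\geq1$ the singular values of $Y$ are uniformly comparable to those of $J^u$. Since $\|(J^u)^{-1}\|\leq e^{-t}$, Lemma \ref{lem:uniform} with $\epsilon=1/m$ gives
\[
\|Y^{-1}\|^{2n}\det Y\leq C\|(J^u)^{-1}\|^2\big(\|J^u\|\,\|(J^u)^{-1}\|^2\big)^m\leq Ce^{-t}.\qedhere
\]
\end{proof}

We give $\Lambda_d$ the Cayley graph whose generators are the nontrivial powers of the $s_i$, called syllables. A word is reduced if no two syllables of the same type $i$ can be brought together by the defining commutations. By Green's normal form theorem \cite{Gre90}, reduced words are geodesic, and two reduced words for the same element differ by such commutations.

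\begin{lemma}\label{lem:vanishing}
Let $p\geq1$, and let $d$ be large enough in terms of $p$. Let $f:\Lambda_d\to\R^n$ be such that $\omega(z)=\max_{z'\sim z}|f(z)-f(z')|$ is in $\ell^p$. Then there is a bi-infinite geodesic $(z_j)$ with $|f(z_{2j})-f(z_{-2j})|\to0$.
\end{lemma}

\begin{proof}
The group $\Lambda_2$ is the reflection group of a right-angled pentagon in $\Hy^2$. Each wall of the tiling has a type $i$. To each wall assign a syllable of $\Lambda_d$ of its type, uniformly and independently at random. A reduced word for $q\in\Lambda_2$ crosses distinct walls; let $\iota(q)\in\Lambda_d$ be the product of their syllables, in order. A commutation in the word exchanges two walls whose syllables commute. So $\iota$ is well defined, and it sends neighbours to neighbours.

By the normal form theorem, $\iota(q)$ determines $q$ and the syllables of the walls crossed. At least $(|q|-1)/2$ letters of a reduced word for $q$ differ from $s_5$. Hence $\iota(q)$ is uniformly distributed on a set with at least $(d-1)^{(|q|-1)/2}$ elements, and these sets are disjoint for distinct $q$. This gives
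\[
\mathbb{E}\sum_{q\in\Lambda_2}(d-1)^{(|q|-1)/2}\,\omega(\iota(q))^p\leq\sum_{z\in\Lambda_d}\omega(z)^p<\infty.
\]
We can therefore fix $\iota$ such that $\omega(\iota(q))\leq C(d-1)^{-|q|/(2p)}$ for all $q$.

The image under $\iota$ of the line through the identity labelled $\dots s_1s_3s_1s_3\dots$ is labelled by a reduced word, so it is a geodesic $(z_j)$. Using radii and circles in $\Hy^2$, we find an absolute constant $C_0$ with the following property. For large $j$, the elements $(s_1s_3)^{\pm j}$ are joined in $\Lambda_2$ by a path of at most $e^{C_0j}$ edges, on which $|q|\geq j/C_0$. Then
\[
|f(z_{2j})-f(z_{-2j})|\leq Ce^{C_0j}(d-1)^{-j/(2pC_0)},
\]
which tends to $0$ if $d-1>e^{2pC_0^2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
Take $d_0$ from Lemma \ref{lem:vanishing} with $p=2n$. Suppose that $\beta(g)\geq1$ and that $\psi:\Lambda_d\to X$ is a quasi-isometric embedding. Let $f=\Phi\circ\psi$. By Morrey's inequality, $\omega(z)^{2n}$ is at most a constant times the integral of $|d\Phi|^{2n}$ over a ball of fixed radius around $\psi(z)$. These balls have bounded overlap, so $\omega\in\ell^{2n}$ by Lemma \ref{lem:Lp}. The geodesic given by Lemma \ref{lem:vanishing} is sent to a quasi-geodesic of $X$, which has two distinct endpoints. So $\Phi$ has distinct limits at its two ends, a contradiction.
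\end{proof}

\section{Manifolds whose horospherical foliations are never $C^1$}

\begin{proposition}\label{prop:construction}
For all $n\geq4$ and $d\geq3$, there is a closed negatively curved $n$-manifold in whose universal cover $\Lambda_d$ embeds quasi-isometrically. For $n=4$ it can be chosen non-orientable.
\end{proposition}

Theorem \ref{thm:examples} follows at once. Indeed, for $d\geq d_0$, Proposition \ref{prop:obstruction} gives $\beta(g)<1$ for every negatively curved metric on this manifold, or on any closed $n$-manifold with quasi-isometric fundamental group. Theorem \ref{thm:main} then rules out a $C^1$ foliation.

\begin{proof}
\emph{A hyperbolic manifold with corners.} Let $\phi$ be the golden ratio, and realize $\Hy^n$ using the form
\[
\langle x,x\rangle=-\phi x_0^2+x_1^2+\dots+x_n^2.
\]
Its Galois conjugate is positive definite. So the isometries of $\Hy^n$ with entries in $\Z[\phi]$ form a cocompact lattice, whose congruence subgroup $\Gamma_0$ of level $3$ is torsion-free. Call \emph{mirror} a hyperplane $u^\perp$ with $u\in\Z[\phi]^{n+1}$ and $\langle u,u\rangle=1$. The corresponding reflections belong to the lattice, so the mirrors are locally finite. If $u'\neq\pm u$, the conjugate of the algebraic integer $\langle u,u'\rangle$ has modulus less than $1$. Hence $\langle u,u'\rangle$ is zero or has modulus greater than $1$, and distinct mirrors are orthogonal or disjoint. They cut $\Hy^n$ into right-angled chambers.

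In the plane $x_3=\dots=x_n=0$, consider the unit vectors $u_1,\dots,u_5$ given by
\[
(0,-1,0),\quad(0,0,-1),\quad(1,\phi,0),\quad(\phi,\phi,\phi),\quad(1,0,\phi).
\]
Cyclically consecutive ones are orthogonal, and the other pairs have product $-\phi$. They are the normals of a right-angled pentagon $\Delta$. A mirror meeting the interior of $\Delta$ must be one of the $\{x_j=0\}$, $j\geq3$. Otherwise it would be orthogonal to all of these, and would cut $\Delta$ into two right-angled polygons with nine vertices in total, which is impossible. So $\Delta$ is a face of a chamber $\mathcal{P}$. Let $F_1,\dots,F_5$ be the facets of $\mathcal{P}$ in the $u_i^\perp$, and $W_1,W_2$ those in $\{x_3=0\}$ and $\{x_4=0\}$. Any two of these seven facets meet, except non-consecutive $F_i$.

The stabilizer $\Gamma_{\mathcal{P}}$ of $\mathcal{P}$ in $\Gamma_0$ acts freely and cocompactly on $\mathcal{P}$. Let $N=\mathcal{P}/\Gamma_{\mathcal{P}}$. For $\gamma\in\Gamma_0$ we have $\langle u,\gamma u'\rangle\equiv\langle u,u'\rangle$ modulo $3$, and $-\phi\not\equiv0,\pm1$. It follows that the facets of $N$ are embedded, that our seven facets have distinct images, and that non-consecutive $F_i$ have disjoint images. We keep the same names for the images. When $n=4$, we can simply take for $N=\mathcal{P}$ the right-angled $120$-cell, for $\Delta$ one of its pentagons, and $\Gamma_{\mathcal{P}}=1$.

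\smallskip
\emph{Gluing.} Let $G=D_1\times D_2\times(\Z/2)^s$, where $D_1$ and $D_2$ are dihedral of order $2d$. For $c=1,2$, attach one standard generator of $D_c$ to $W_c$, and the other to both $F_c$ and $F_{c+2}$. Attach its own factor $\Z/2$ to each of the $s$ remaining facets of $N$. Form $M$ from $G\times N$ by identifying $(a,x)$ with $(ar,x)$ whenever $r$ is attached to a facet containing $x$.

Since $F_c\cap F_{c+2}=\emptyset$, this is a closed manifold. It is hyperbolic, except along two codimension two submanifolds $\Sigma_c$ lying over $W_c\cap(F_c\cup F_{c+2})$, where the cone angle is $d\pi$. Near a point of $\Sigma_1\cap\Sigma_2$, the metric is
\begin{equation}\label{eq:warped}
g_B+\sinh^2(r_1)\,d\theta_1^2+\sinh^2(r_2)\,d\theta_2^2,\qquad\theta_c\in\R/d\pi\Z.
\end{equation}
Here $B$ is a quadrant of $\Hy^{n-2}$ bounded by two orthogonal hyperplanes, and $r_1,r_2$ are the distances to them. Near the other points of $\Sigma_c$ we have the same expression with a single circle, over a half-space of $\Hy^{n-1}$.

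\smallskip
\emph{Smoothing.} We adapt \cite{GT87}. Choose $r_0>0$ so small that the $r_0$-tubes around $\Sigma_1$ and $\Sigma_2$ are covered by these models. Since $2/d<\sinh(r_0)/r_0<\cosh r_0$, there is a smooth function $\sigma$ with $\sigma',\sigma''>0$ on $(0,\infty)$, equal to $\frac2d\sinh$ near $0$ and to $\sinh$ on $[r_0,\infty)$. Replace $\sinh(r_c)$ with $\sigma(r_c)$ in each tube. This makes the cone angles $2\pi$, and yields a smooth $G$-invariant metric.

Let us check the curvature. Put $\sigma_c=\sigma(r_c)$, and let $e_c$ be the unit vector in the direction $\theta_c$. Where $r_1,r_2>0$, the curvature operator of the modified metric \eqref{eq:warped} is block diagonal on
\[
\textstyle\bigwedge^2TB\ \oplus\ (TB\wedge e_1)\ \oplus\ (TB\wedge e_2)\ \oplus\ \R\, e_1\wedge e_2,
\]
with blocks
\[
-1,\qquad-\frac{\nabla^2\sigma_1}{\sigma_1},\qquad-\frac{\nabla^2\sigma_2}{\sigma_2},\qquad-\frac{\langle\nabla\sigma_1,\nabla\sigma_2\rangle}{\sigma_1\sigma_2}.
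\]
They are negative definite, because in $B$
\begin{align*}
\nabla^2\sigma_c&=\sigma''(r_c)\,dr_c^2+\sigma'(r_c)\tanh(r_c)\,(g_B-dr_c^2),\\
\langle\nabla r_1,\nabla r_2\rangle&=\tanh(r_1)\tanh(r_2).
\end{align*}
The same computation applies with a single circle. Where $r_c$ is close to $0$, the change of variable $\theta_c\mapsto2\theta_c/d$ absorbs the $c$-th circle into the hyperbolic base, leaving one circle or none. So the curvature is negative on $\Sigma_1\cup\Sigma_2$ as well.

\smallskip
\emph{The fundamental group.} Let $\mathcal{W}$ be the Coxeter group with one generator for each facet of $\mathcal{P}$, and one relation for each pair of adjacent facets. The product of such a pair has order $d$ if it lies over $(W_c,F_c)$ or $(W_c,F_{c+2})$, and order $2$ otherwise. The reflection orbifold $M/G$ has fundamental group $\Pi=\mathcal{W}\rtimes\Gamma_{\mathcal{P}}$ (see \cite{Dav08}), which contains $\pi_1(M)$ with finite index.

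Let $\mathcal{C}\subset\mathcal{W}$ be the Coxeter subgroup with generators $f_1,\dots,f_5,w_1,w_2$, corresponding to our seven facets. Send the generator of each $\Gamma_{\mathcal{P}}$-translate of one of these facets to the generator of that facet. Send all other generators, and $\Gamma_{\mathcal{P}}$, to the identity. If translates of two of the seven facets are adjacent, then those two facets are themselves adjacent, with the same order. We have thus defined a retraction $\Pi\to\mathcal{C}$, and so $\mathcal{C}$ is undistorted in $\Pi$. Now set
\[
s_1=f_1w_1,\quad s_2=f_2w_2,\quad s_3=f_3w_1,\quad s_4=f_4w_2,\quad s_5=f_5.
\]
In these generators the presentation of $\mathcal{C}$ becomes that of $\Lambda_d\rtimes(\Z/2)^2$, where $w_c$ inverts $s_c$ and $s_{c+2}$ and fixes the other $s_i$. Hence $\Lambda_d$ embeds quasi-isometrically in $\Pi$, and so in the universal cover of $M$.

Finally, let $n=4$, so that $s=114$. The product of five distinct generators of $(\Z/2)^s$ is a central involution of $G$ which reverses the orientation of $M$. It acts freely, because no five facets of the $120$-cell have a common point. The quotient of $M$ by this isometry is the required non-orientable manifold.
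\end{proof}

\end{document}
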